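\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\bar\zeta}

\title{On the regularity problem of Einstein metrics with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a regularity theorem for weak Einstein metrics with cone singularities in codimension two. It holds in every dimension and for every cone angle in $(0,2\pi)$. No K\"ahler structure is assumed, and the singular set is a priori only a closed set. Near a point with tangent cone $C_\beta\times\R^{m-2}$, at which the volume density is continuous along the singular set, we show that the singular set is a submanifold, the cone angle is constant, and the metric is H\"older continuous in polar coordinates. The H\"older exponents are those found by Chen--Wang for K\"ahler--Einstein metrics. As applications we obtain an analogue of Allard's generic regularity theorem, and a compactness theorem for Einstein edge metrics with angle at most $\pi$. The main step is a Liouville theorem for the linearized Einstein equation on the flat cone.
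\end{abstract}

\tableofcontents

\section{Introduction.}

Fix $m\geq3$, put $k=m-2$, and let $\beta\in(0,1)$. The model of a conical singularity in codimension two is the space $M_\beta=C_\beta\times\R^k$, with the flat metric
\[
g_\beta=dr^2+\beta^2r^2d\theta^2+\sum_{a=1}^k dw^a\otimes dw^a,\qquad \theta\in\R/2\pi\Z .
\]
We call $\{r=0\}$ the \emph{axis} and denote its complement by $M_\beta^\circ$. We set
\[
\alpha_\beta=\min\{1,\tfrac1\beta-1\}.
\]
Our question is whether a solution of the Einstein equation which resembles $M_\beta$ in a weak sense must resemble it in a strong sense. The two senses are as follows.

\begin{Def}[Weak conical Einstein spaces]\label{def weak}
A \emph{weak conical Einstein space} is a non-collapsed $\RCD(K,m)$ space $(X,d,\Ha^m)$ with a closed nowhere dense subset $\Sigma$, such that $X\setminus\Sigma$ is locally isometric to a smooth Riemannian manifold with $\Ric=\lambda g$ for a constant $\lambda$. We write
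\[
r=d(\cdot,\Sigma),\qquad \vartheta(x,s)=\frac{\Ha^m(B(x,s))}{\omega_ms^m},\qquad \Theta(x)=\lim_{s\to0}\vartheta(x,s),
\]
where $\omega_m$ is the volume of the Euclidean unit ball.
\end{Def}

\begin{rmk}
The $\RCD$ condition is the weak form of the requirement that cone angles do not exceed $2\pi$. It holds for compact Einstein manifolds with edge singularities of angle less than $2\pi$ \cite{BKMR}, and for conical K\"ahler--Einstein metrics along simple normal crossing divisors \cite{dBS}. It is preserved under non-collapsed Gromov--Hausdorff limits. On the axis of $M_\beta$ we have $\Theta=\beta$.
\end{rmk}

For a tensor $T$ on $X\setminus\Sigma$, the notation $T=O(r^a)$ means that $|\nabla^lT|\leq C_lr^{a-l}$ for every $l\geq0$.

\begin{Def}[Edge points]\label{def edge}
A point $p\in\Sigma$ is an \emph{edge point of angle $2\pi\beta$ and class $C^\alpha$} if there is a bi-Lipschitz homeomorphism $(\rho,\theta,w)$ from a neighborhood of $p$ onto a neighborhood of the origin in $M_\beta$, which takes $\Sigma$ to the axis, is a diffeomorphism elsewhere, and satisfies
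\begin{equation}\label{equ edge}
g=d\rho^2+\beta^2\rho^2d\theta^2+h_{ab}\,dw^adw^b+O(r^\alpha),\qquad dh_{ab}=O(r^{\alpha-1}).
\end{equation}
In particular the coefficients of $g$ in the coframe $d\rho,\rho\,d\theta,dw^a$ are $C^\alpha$ up to the axis.
\end{Def}

For K\"ahler--Einstein metrics the passage from weak to strong is well understood. Donaldson \cite{Don} built the linear theory on $M_\beta$, and Jeffres--Mazzeo--Rubinstein \cite{JMR} and Guenancia--P\u aun \cite{GP} solved the conical Monge--Amp\`ere equation. Chen--Donaldson--Sun \cite{CDS} proved a regularity theorem for limits of conical metrics. Chen--Wang \cite{CW} showed that a K\"ahler--Einstein metric which is uniformly equivalent to the model along a smooth divisor is of class $C^\alpha$ for all $\alpha<\alpha_\beta$. Klemmensen \cite{Kl} has an analogue at isolated conical points. The arguments of \cite{CDS,CW} use holomorphic coordinates in which the singular set is a hyperplane, and a scalar equation which can be differentiated along it.

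A general Einstein metric provides neither. Einstein edge metrics have been studied under an assumed asymptotic form, by Atiyah--LeBrun \cite{AL} in dimension four and by Hodgson--Kerckhoff \cite{HK} and Mazzeo--Montcouquiol \cite{MM} in dimension three. For limit spaces with only a lower Ricci bound, the codimension two stratum is rectifiable \cite{CJN}, and it can be a Cantor set \cite{LN}. We know of no earlier theorem which derives the edge structure from the Einstein equation outside the K\"ahler or constant curvature settings. We prove the following.

\begin{thm}\label{thm main}
Let $X$ be a weak conical Einstein space and $p\in\Sigma$. Suppose that one tangent cone at $p$ is $M_\beta$, with $0<\beta<1$, and that $\Theta|_\Sigma$ is continuous at $p$. Then for every $\alpha\in(0,\alpha_\beta)$, the point $p$ is an edge point of angle $2\pi\beta$ and class $C^\alpha$, and near $p$
\[
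\Rm=O(r^{\alpha-1}).
\]
\end{thm}

Both hypotheses hold at every edge point, so the theorem characterizes edge points. It also shows that the curvature is square integrable near them. To state a global consequence, let $\Sigma_2$ be the set of points at which some tangent cone is $M_\beta$ for some $\beta<1$. We say that $\Sigma$ has \emph{pure codimension two} if $\Sigma_2$ is dense in $\Sigma$.

\begin{cor}\label{cor generic}
Let $X$ be a weak conical Einstein space whose singular set has pure codimension two.
\begin{enumerate}
\item If $\Theta\leq1-\delta$ on $\Sigma$ for some $\delta>0$, then the edge points form an open dense subset of $\Sigma$.
\item Suppose that, for one $\beta\in(0,1)$, every tangent cone at a point of $\Sigma$ which splits off $\R^{m-2}$ is $M_\beta$. Then all points of $\Sigma$ outside a closed set of Hausdorff dimension at most $m-3$ are edge points.
\end{enumerate}
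\end{cor}

\begin{rmk}
The first statement is the analogue for Einstein metrics of Allard's theorem \cite{Al} on stationary varifolds with density bounded below. The bound on $\Theta$ cannot be dropped. Take the product of $\R^k$ with a flat surface whose cone points have summable angle defects and are dense in a Cantor set. This space has no edge point.
\end{rmk}

Our estimates are uniform, and they give a compactness theorem. By an \emph{Einstein edge space of angle $2\pi\beta$} we mean a weak conical Einstein space in which every point of $\Sigma$ is an edge point of that angle.

\begin{thm}\label{thm compact}
Let $\beta\leq\frac12$. Let $X_j$ be compact Einstein edge spaces of angle $2\pi\beta$, with $|K_j|$, $|\lambda_j|$, the diameters and $\int|\Rm|^{m/2}$ bounded above, and the volumes bounded below. Then a subsequence converges to a space $X$ with a finite subset $S$ such that $X\setminus S$ is a smooth Einstein manifold outside a relatively closed set $\Sigma$, and every point of $\Sigma$ is an edge point of angle $2\pi\beta$. The convergence is smooth away from $S\cup\Sigma$, and the estimates \eqref{equ edge} hold uniformly near each point of $\Sigma$.
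\end{thm}

\begin{rmk}
For smooth metrics this is the compactness theorem of Anderson \cite{An1}, Bando--Kasue--Nakajima \cite{BKN} and Tian \cite{Ti}, who also describe the points of $S$. For Einstein edge-cone metrics in the sense of \cite{AL} on a fixed four-manifold $M$, the curvature integral is a universal multiple of $\chi(M)-(1-\beta)\chi(\Sigma)$, so its bound is automatic. When $\beta>\frac12$, two parallel sheets of a flat product can merge into one sheet of angle $2\pi(2\beta-1)$, with no concentration of curvature.
\end{rmk}

All these results rest on the following estimate.

\begin{thm}[$\eps$-regularity]\label{thm eps}
Given $m$, $\beta\in(0,1)$ and $\alpha\in(0,\alpha_\beta)$, there are $\eps,c>0$ with the following property. Let $X$ be a weak conical Einstein space with $|K|,|\lambda|\leq\eps$, and let $p\in\Sigma$. Suppose that
\begin{itemize}
\item $B(p,2)$ is $\eps$-close, in the pointed Gromov--Hausdorff sense, to the ball of radius $2$ about the origin of $M_\beta$;
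\item $\Theta\leq\beta+\eps$ on $\Sigma\cap B(p,2)$.
\end{itemize}
Then $\Theta$ is equal to a constant $\beta_0$ on $\Sigma\cap B(p,c)$, and there are coordinates as in Definition \ref{def edge}, of angle $2\pi\beta_0$, on a neighborhood of $B(p,c)$. Moreover $\Rm=O(r^{\alpha-1})$ there, and
\begin{equation}\label{equ volume}
|\vartheta(x,s)-\beta_0|\leq Cs^\alpha\qquad\text{for }x\in\Sigma\cap B(p,c),\ s\leq c.
\end{equation}
All constants in these estimates depend only on $m,\beta,\alpha$.
\end{thm}

\begin{cor}[Liouville theorem]\label{cor Liouville}
Let $X$ be a weak conical Einstein space with $K=\lambda=0$ and $\Sigma\neq\emptyset$. If $M_\beta$ is a tangent cone at infinity and $\Theta\leq\beta+\eps(m,\beta)$ on $\Sigma$, then $X$ is isometric to $M_\beta$.
\end{cor}

\begin{rmk}
We do not classify the tangent cones of an Einstein metric which is only uniformly equivalent to $g_\beta$, with a large constant. In the K\"ahler case that classification is part of \cite{CW}, and it is not a consequence of our results. We also do not treat points where several sheets of $\Sigma$ merge.
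\end{rmk}

The proof uses no gauge. We take a harmonic map $u$ to $\R^k$ which approximates the tangential coordinates, and estimate its Hessian by blowing up. The difficulty is that the linearized Einstein equation has scale invariant solutions in which the tangential metric changes by $\mu^{ab}\log r$. They are tangent to the Kasner metrics, and no estimate for the curvature alone can make them decay. We exclude them by two facts. Bochner's inequality makes the matrix $\mu$ non-negative, and one component of the Einstein equation makes it trace free. Every other singular solution is excluded by the Bianchi identities and the holonomy around the axis. The use of harmonic splitting maps and of their linear renormalizations comes from \cite{CN,CJN}, and the derivation of weighted estimates from Liouville theorems follows Simon \cite{Si}.

\medskip
\textbf{Constants.} In Sections \ref{sec blowup}--\ref{sec coord}, the numbers $m,\beta,\alpha$ are fixed, and $C$ and $c$ depend only on them. Indices $a,b,c,d$ run from $1$ to $k$, and Greek indices run over all directions. We pass to subsequences without comment.

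\section{Blow-ups at singular points.}\label{sec blowup}

We use the following known facts.
\begin{itemize}
\item Non-collapsed $\RCD$ spaces satisfy Gromov compactness, volume convergence and the Bishop--Gromov inequality, so $\Theta$ is lower semicontinuous. The points at which no tangent cone splits off $\R^{m-2}$ form a set of dimension at most $m-3$ \cite{DG2}. If $K=0$ and $\vartheta(x,\cdot)$ is constant, then the space is a metric cone with vertex $x$ \cite{DG1}. By the splitting theorem, the vertices of such a cone form a Euclidean factor.
\item Harmonic functions satisfy the Cheng--Yau gradient estimate \cite{Ji} and the Bochner inequality $\Delta|\nabla v|^2\geq2K|\nabla v|^2$ \cite{EKS}. Subsolutions satisfy the mean value inequality. Locally uniform limits of harmonic functions along a convergent sequence of spaces are harmonic, and every harmonic function on a ball of the limit is such a limit on smaller balls \cite{AH}.
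\item Smooth Einstein balls with bounded Einstein constants which converge to a Euclidean ball converge smoothly in the interior \cite{An2,CC}. A non-collapsed limit of smooth balls with bounded Ricci curvature has no singularities in codimension two \cite{CN}.
\end{itemize}

\begin{lem}\label{lem axis}
Suppose that balls in weak conical Einstein spaces, with $K_j,\lambda_j\to0$ and with $\Theta\leq(1+\beta)/2$ on $\Sigma_j$, converge to a ball in $M_\beta$. Then $\Sigma_j$ converges locally to the axis in the Hausdorff sense, and the metrics converge smoothly away from the axis.
\end{lem}

\begin{proof}
At points converging to a point off the axis, $\Theta\to1$ by volume convergence and the Bishop--Gromov inequality. So such points are eventually not in $\Sigma_j$, and the convergence is smooth there. If a point of the axis had a neighborhood which contained no limit of singular points, this neighborhood would be a limit of smooth Einstein manifolds, contrary to \cite{CN}.
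\end{proof}

Call a sequence $(X_j,p_j)$ \emph{admissible} if it satisfies the hypotheses of Theorem \ref{thm eps} with $\eps_j\to0$. A property which holds for large $j$ along every admissible sequence holds as soon as $\eps$ is small.

\begin{lem}\label{lem scales}
Let $(X_j,p_j)$ be admissible, $x_j\in\Sigma_j\cap B(p_j,1)$ and $s_j\to0$. Then $(X_j,s_j^{-1}d,x_j)\to(M_\beta,0)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem axis}, volume convergence and the Bishop--Gromov inequality,
\begin{equation}\label{equ pinch}
\vartheta(x,s)=\beta+o(1)\quad\text{uniformly for }x\in\Sigma_j\cap B(p_j,\tfrac32),\ s\leq\tfrac14 .
\end{equation}
Let $D_j(s)$ be the pointed Gromov--Hausdorff distance from $s^{-1}B(x_j,s)$ to the unit ball of $M_\beta$. It tends to zero when $s$ stays in a compact subset of $(0,\frac14]$. If the lemma fails, then for every sufficiently small $\eta>0$ there are $t_j\to0$ with $D_j(t_j)>\eta$ and $D_j(2t_j)\leq\eta$. Let $(Y,y)$ be a limit of $(X_j,t_j^{-1}d,x_j)$. By \eqref{equ pinch}, $Y$ is a cone of density $\beta$, and every limit of singular points is a vertex.

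By Lemma \ref{lem axis} and compactness, if $\eta$ is small then $Y$ contains limits of singular points close to the points $0,e_1,\dots,e_k$ of the axis. Hence the Euclidean factor of vertices has dimension at least $k$. So $Y$ is the product of $\R^k$ with the cone over a circle or an interval. The interval is excluded for small $\eta$, because $D_j(2t_j)\leq\eta$. Thus $Y=M_\beta$, which contradicts $D_j(t_j)>\eta$.
\end{proof}

Lemmas \ref{lem axis} and \ref{lem scales} have two consequences for small $\eps$. First, each $y\in B(p,\frac12)\setminus\Sigma$ with $r(y)\leq\frac1{100}$ is joined to a point where $r\geq2r(y)$ by a curve of length at most $2r(y)$ on which $r\geq r(y)/2$. We iterate this until $r$ reaches a given size $s\leq\frac1{100}$. The resulting \emph{escape curve} has length at most $Cs$, and
\begin{equation}\label{equ escape}
\int\frac{dl}{r}\leq C\Big(1+\log\frac{s}{r(y)}\Big),\qquad \int r^{\alpha-1}dl\leq Cs^\alpha .
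\end{equation}
Second, for a fixed small $\tau$, each set $\Sigma\cap B(x,s)$ is covered by $\tau^{-k-1}$ balls of radius $\tau s$ centered on $\Sigma$. Iteration gives, for $x\in\Sigma\cap B(p,\frac34)$ and $t\leq s\leq\frac1{100}$,
\begin{equation}\label{equ tube}
\Ha^m\big(B(x,s)\cap\{r<t\}\big)\leq Cs^{m-1}t .
\end{equation}

By \cite{AH} we can choose, for each $X$, a harmonic map $u:B(p,\frac32)\to\R^k$ in such a way that $u_j\to w$ uniformly along admissible sequences. The next lemma is a simple case of the transformation theorems of \cite{CN,CJN}. We prove it by the three circle argument of \cite{Di}.

\begin{lem}\label{lem transform}
In the situation of Lemma \ref{lem scales}, there are $A_j\in GL_k(\R)$ such that $s_j^{-1}A_j(u_j-u_j(x_j))\to w$ locally uniformly on $M_\beta$, and smoothly on $M_\beta^\circ$.
\end{lem}

\begin{proof}
The homogeneous harmonic functions on $M_\beta$ have degrees $l/\beta+l'$, where $l,l'\geq0$ are integers. Those of degree less than $1+\alpha_\beta$ span the affine functions of $w$. Let $\|v\|_s^2$ be the mean of $v^2$ over $B(x_j,s)$. For large $j$, all $s\leq\frac18$, and all harmonic $v$ on $B(x_j,2s)$, we claim that
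\[
\|v\|_{2s}\leq2^{1+\alpha}\|v\|_s\quad\Longrightarrow\quad\|v\|_s\leq2^{1+\alpha}\|v\|_{s/2}.
\]
Otherwise rescaling gives a harmonic function on the ball of radius $2$ in $M_\beta$ with $\|v\|_1=1$, $\|v\|_2\leq2^{1+\alpha}$ and $\|v\|_{1/2}\leq2^{-1-\alpha}$. Expand it in homogeneous terms. The Cauchy--Schwarz inequality gives $\|v\|_1^2\leq\|v\|_2\|v\|_{1/2}$, and here equality holds. So $v$ is homogeneous of degree $1+\alpha$, which is impossible.

For large $j$, every function $\xi\cdot(u_j-u_j(x_j))$ with $\xi\in\R^k$ satisfies the hypothesis of the claim at $s=\frac18$, and hence at all smaller dyadic scales. Choose $A_j$ so that the components of the rescaled map are orthonormal on the unit ball. They converge to linearly independent harmonic functions which vanish at the origin and grow at rate at most $1+\alpha$. These are linear functions of $w$, and we adjust $A_j$ by a fixed matrix.
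\end{proof}

For small $\eps$ it follows that $du$ has rank $k$ on $B(p,\frac12)\setminus\Sigma$. Put $h^{ab}=\langle\nabla u^a,\nabla u^b\rangle$, let $h_{ab}$ be the inverse matrix, and define
\[
e=r\,\big(h_{ab}\langle\nabla^2u^a,\nabla^2u^b\rangle\big)^{1/2}.
\]
The function $e$ is unchanged by rescaling the metric and by affine changes of $u$. By Lemmas \ref{lem axis}--\ref{lem transform},
\begin{equation}\label{equ small}
\sup_{B(p_j,1/2)\setminus\Sigma_j}\big(e+r^2|\Rm|\big)\to0\quad\text{along admissible sequences.}
\end{equation}
For $v=\xi\cdot u$ with $\xi\ne0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{equ loggrad}
\big|\nabla\log|\nabla v|^2\big|\leq2e/r .
\end{equation}

\section{Liouville theorems for the linearized equations.}\label{sec linear}

On $M_\beta^\circ$ we use the local flat coordinates $\zeta=re^{i\beta\theta}$ and $w^a$, so that $\Delta=4\partial_\zeta\partial_{\bz}+\Delta_w$. A component of a tensor has \emph{spin} $s$ if it has $s$ more indices $\zeta$ than $\bz$. It is multiplied by $e^{-2\pi is\beta}$ on going around the axis, so its absolute value is single valued. We need two facts about a harmonic component $f$ of spin $s$.

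\medskip\noindent
\textbf{(F1)} \emph{If $f$ is bounded and tends to $0$ as $r\to\infty$, uniformly in $w$, then $f=0$.} Indeed $|f|$ is subharmonic. Compare it on $\{0<r<L\}$ with the harmonic function
\[
\sup_{r=L}|f|+\delta\log(L/r)+\delta\big(|w|^2+\tfrac k2(L^2-r^2)\big),
\]
and let $\delta\to0$ and then $L\to\infty$.

\medskip\noindent
\textbf{(F2)} \emph{If $\partial_{\bz}f=0$ and $|f|\leq C\max\{r^{\gamma},r^{\gamma'}\}$, and no number $l/\beta-s$ with $l\in\Z$ lies in $[\gamma,\gamma']$, then $f=0$.} Indeed $f$ is bounded and harmonic in $w$, hence independent of $w$. Then $\zeta^sf$ is a single valued holomorphic function of $\zeta^{1/\beta}$, and all its Laurent coefficients vanish.

\medskip
The hypotheses of the two propositions below are preserved by convolution in $w$ with a non-negative function in $C_c^\infty(\R^k)$. It is enough to prove that such convolutions vanish. \emph{We may therefore assume that all $w$-derivatives of the given tensors obey the same growth bounds as the tensors themselves.} In this section $A\lesssim B$ means $|A|\leq CB$ for $r\leq1$, uniformly in $w$, together with the same bound for each $w$-derivative of $A$. A \emph{Weyl field} is a tensor field with the algebraic symmetries of a Ricci-flat curvature tensor.

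\begin{prop}\label{prop Hessian Liouville}
Let $H^1,\dots,H^k$ be trace-free symmetric $2$-tensors on $M_\beta^\circ$ with $\Delta H^a=0$ and $|H|\leq Cr^{-1}(1+r)^\alpha$. Suppose that there are a Weyl field $R$ and functions $G^{ab}=G^{ba}$ such that
\begin{equation}\label{equ linear}
\nabla_\mu H^a_{\nu\sigma}-\nabla_\nu H^a_{\mu\sigma}=R_{\mu\nu\sigma a},\qquad \nabla_\mu G^{ab}=H^a_{\mu b}+H^b_{\mu a}.
\end{equation}
Suppose also that for each $\xi\in\R^k$ the function $G^{ab}\xi_a\xi_b$ is bounded above on bounded sets. Then $H=0$.
\end{prop}

\begin{proof}
Contracting the first equation in \eqref{equ linear} gives $\operatorname{div}H^a=0$. Hence $\Delta G^{ab}=0$.

\emph{Step 1: there is no logarithmic term.} Let $\bar G$ be the average of $G$ in $\theta$. Since $\partial_cG\lesssim r^{-1}$,
\begin{equation}\label{equ average}
(r\partial_r)^2\bar G=-r^2\Delta_w\bar G\lesssim r .
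\end{equation}
So there is a matrix function $\mu(w)$ with $r\partial_r\bar G-\mu\lesssim r$. The upper bound on $G$ gives $\mu\geq0$.

The equation $\Ric_{\zeta\zeta}=0$ for $R$ reads $\sum_aR_{\zeta a\zeta a}=0$. By \eqref{equ linear} it becomes
\[
\partial_\zeta^2\tr G=2\sum_a\partial_aH^a_{\zeta\zeta}\lesssim r^{-1}.
\]
Multiply by $\zeta^2$ and average in $\theta$. Since $\zeta\partial_\zeta=\frac12(r\partial_r-\frac i\beta\partial_\theta)$, we obtain
\[
\tfrac14(r\partial_r)^2\tr\bar G-\tfrac12r\partial_r\tr\bar G\lesssim r .
\]
With \eqref{equ average} this gives $\tr\mu=0$. Therefore $\mu=0$.

\emph{Step 2: $G$ is constant.} We now have $\partial_r\partial_c\bar G\lesssim1$. The oscillation of $\partial_cG$ on each circle is bounded, because $\nabla\partial_cG\lesssim r^{-1}$. So $\partial_cG$ is bounded for $r\leq1$, and it decays like $r^{\alpha-1}$ at infinity. By (F1) it vanishes. Thus $G$ is a harmonic function on $C_\beta$, bounded near the vertex, which grows at rate at most $\alpha<1/\beta$. It is constant.

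\emph{Step 3: the remaining components.} We now have $H^a_{\mu b}=-H^b_{\mu a}$. The components $H^a_{bc}$ are skew in $a,b$ and symmetric in $b,c$, so they vanish. Then $H^a_{\zeta\bz}=0$, as $H^a$ is trace free. There remain $t^{ab}=H^a_{\zeta b}$, which is skew and of spin $1$, and $S^a=H^a_{\zeta\zeta}$, of spin $2$. The symmetry of $R_{\zeta b\zeta a}$ in $a,b$ and the equation $\operatorname{div}H^a=0$ give
\begin{equation}\label{equ tS}
2\partial_\zeta t^{ab}=\partial_bS^a-\partial_aS^b,\qquad \operatorname{Re}\partial_{\bz}t^{ab}=0,\qquad 2\partial_{\bz}S^a=-\sum_b\partial_bt^{ab}.
\end{equation}
By the first equation, $\partial_\zeta t\lesssim r^{-1}$. The function $f=\partial_{\bz}t^{ab}$ is purely imaginary, and $\partial_\zeta f=-\frac14\Delta_wt^{ab}\lesssim r^{-1}$. So $\partial_rf\lesssim r^{-1}$, and integration from $r=1$ gives $f\lesssim1+|\log r|$. Hence both normal derivatives of $t$ are $\lesssim r^{-1}$. Integrating once around the axis, we get
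\[
(e^{-2\pi i\beta}-1)\,t\lesssim1 .
\]
So $t$ is bounded, and $t=0$ by (F1). Finally $\partial_{\bz}S^a=0$ by \eqref{equ tS}. No number $l/\beta-2$ lies in $[-1,\alpha-1]$, because $1+\alpha<1/\beta$. By (F2), $S^a=0$.
\end{proof}

\begin{prop}\label{prop curvature Liouville}
Let $R$ be a Weyl field on $M_\beta^\circ$ which satisfies the second Bianchi identity and $|R|\leq Cr^{\alpha-2}(1+r)$. Then $R=0$.
\end{prop}

\begin{proof}
The Bianchi identity gives $\operatorname{div}R=0$ and then $\Delta R=0$. By the algebraic symmetries, every component of spin $s\in\{0,\pm1\}$ is a linear combination of components $R_{\mu\nu ab}$ of spin $s$. Explicitly,
\[
R_{\zeta a\bz b}+R_{\bz a\zeta b}=-\tfrac12\sum_cR_{cacb},\qquad R_{\zeta a\bz b}-R_{\bz a\zeta b}=R_{\zeta\bz ab},
\]
while $R_{\zeta\bz\zeta\bz}$ is a multiple of $\sum_aR_{\zeta a\bz a}$, and $R_{\zeta\bz\zeta a}$ is a multiple of $\sum_cR_{\zeta cac}$. Now
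\[
\partial_\zeta R_{\mu\nu ab}=-\partial_aR_{\mu\nu b\zeta}-\partial_bR_{\mu\nu\zeta a},
\]
and likewise for $\bz$. So for $|s|\leq1$, the $\zeta$-derivative of a component of spin $s$ is a sum of $w$-derivatives of components of spin $s+1$. Its $\bz$-derivative is a sum of $w$-derivatives of components of spin $s-1$.

It follows that the components of spin $\pm1$ have radial derivative $\lesssim r^{\alpha-2}$, and so are $\lesssim r^{\alpha-1}$. Then the components of spin $0$ have radial derivative $\lesssim r^{\alpha-1}$, and so are bounded. They vanish by (F1).

A component of spin $1$ is now annihilated by $\partial_{\bz}$, and it is bounded by $Cr^{\alpha-1}$ everywhere. It vanishes by (F2), since $0<\alpha<1/\beta$. The components of spin $2$ are the $R_{\zeta a\zeta b}$, and
\[
\partial_{\bz}R_{\zeta a\zeta b}=-\partial_\zeta R_{\zeta ab\bz}-\partial_bR_{\zeta a\bz\zeta}=0 .
\]
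They vanish by (F2), since no number $l/\beta$ lies in $[\alpha,1+\alpha]$. The components of negative spin are complex conjugates of these.
\end{proof}

\section{The Hessian and curvature estimates.}\label{sec estimates}

On the Einstein manifold $X\setminus\Sigma$ we have
\begin{equation}\label{equ elliptic}
\Delta\nabla^2u=\Rm*\nabla^2u,\qquad\Delta\Rm=\Rm*\Rm .
\end{equation}
By \eqref{equ small}, pointwise bounds for $\nabla^2u$ or $\Rm$ therefore give the corresponding bounds for all their derivatives. The Ricci identity expresses $\Rm(\cdot,\cdot,\cdot,\nabla u^a)$ as an antisymmetrization of $\nabla^3u^a$. Only the sectional curvature of the plane $\ker du$ is not determined in this way, and it is determined by the Einstein equation. Hence, wherever $(h^{ab})$ is uniformly positive and bounded,
\begin{equation}\label{equ Rm by u}
|\Rm|\leq C\big(|\nabla^3u|+|\lambda|\big).
\end{equation}

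\begin{prop}\label{prop Hessian}
If $\eps$ is small, then on $B(p,\frac14)\setminus\Sigma$ we have $C^{-1}\leq(h^{ab})\leq C$ and $\nabla^2u=O(r^{\alpha-1})$.
\end{prop}

\begin{proof}
Let $D=\frac12-d(p,\cdot)$. We first show that $e\leq C(r/D)^\alpha$ on $B(p,\frac12)\setminus\Sigma$. If not, there are an admissible sequence and numbers $\eta_j>0$ such that
\[
Q_j=\sup\ e\,\Big(\frac{D}{r+\eta_j}\Big)^\alpha\longrightarrow\infty .
\]
Each $Q_j$ is finite by \eqref{equ small}. Choose $y_j$ at which at least half of the supremum is attained, and put $s_j=r(y_j)$ and $e_j=e(y_j)$. Since $e_j\to0$, we have
\[
D(y_j)/(s_j+\eta_j)\to\infty,\qquad s_j\to0,\qquad e_j/s_j^\alpha\to\infty .
\]
Rescale distances by $s_j^{-1}$, and take as base point a point $x_j\in\Sigma_j$ nearest to $y_j$. The spaces converge to $M_\beta$ by Lemma \ref{lem scales}, and $y_j\to y$ with $r(y)=1$. The rescaled constants $K_j,\lambda_j$ are $o(e_j)$. By the choice of $y_j$, on each bounded set and for large $j$,
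\begin{equation}\label{equ growth}
e\leq3e_j\max\{1,r\}^\alpha .
\end{equation}
By Lemma \ref{lem transform}, after affine changes we may assume that $u_j\to w$ and $h^{ab}(y_j)=\delta^{ab}$.

By \eqref{equ elliptic}, \eqref{equ Rm by u} and \eqref{equ growth}, the tensors
\[
e_j^{-1}\nabla^2u_j^a,\qquad e_j^{-1}\Rm,\qquad e_j^{-1}(h^{ab}-\delta^{ab})
\]
converge smoothly on $M_\beta^\circ$. Call the limits $H^a$, $R$, $G^{ab}$. Then $R$ is a Weyl field, the $H^a$ are trace free and harmonic, $|H|\leq3r^{-1}\max\{1,r\}^\alpha$, and $|H|(y)=1$. With a suitable sign for $R$, the equations \eqref{equ linear} hold.

We check that $G$ is bounded above on bounded sets. Fix $L\geq2$ and a unit vector $\xi$, and let $v=\xi\cdot u_j$. Integrate \eqref{equ loggrad} along an escape curve up to $r\approx1$, and then along a curve to $y_j$ which stays away from the axis. By \eqref{equ escape} and \eqref{equ growth},
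\[
\big|\log|\nabla v|^2\big|\leq C_Le_j(1+|\log r|)\quad\text{on }B(x_j,2L)\setminus\Sigma_j .
\]
The gradient estimate gives $|\nabla v|\leq C_L$ on this ball. Since $t-1\leq t\log t$ for $t\geq1$, the estimate \eqref{equ tube} gives
\[
\int_{B(x_j,2L)}\big(|\nabla v|^2-1\big)_+\leq C_Le_j .
\]
The Bochner inequality holds across $\Sigma_j$, so $\Delta|\nabla v|^2\geq-C_Le_j$ on the whole ball. By the mean value inequality, $|\nabla v|^2-1\leq C_Le_j$ on $B(x_j,L)$. Hence $G^{ab}\xi_a\xi_b\leq C_L$ on the ball of radius $L$ in $M_\beta$.

Proposition \ref{prop Hessian Liouville} now gives $H=0$, a contradiction. Thus $e\leq Cr^\alpha$ on $B(p,\frac38)\setminus\Sigma$. Where $r\geq\frac1{100}$, the matrix $(h^{ab})$ is close to the identity. Integrating \eqref{equ loggrad} along escape curves and using \eqref{equ escape}, we get the two-sided bound for $(h^{ab})$. The estimate for $\nabla^2u$ and its derivatives follows.
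\end{proof}

By \eqref{equ Rm by u}, we now have $\Rm=O(r^{\alpha-2})$. A second blow-up gains a full power of $r$.

\begin{prop}\label{prop curvature}
If $\eps$ is small, then $\Rm=O(r^{\alpha-1})$ on $B(p,\frac18)\setminus\Sigma$.
\end{prop}

\begin{proof}
The function $q=r^{2-\alpha}|\Rm|$ is at most $C$ on $B(p,\frac14)\setminus\Sigma$. Let $D=\frac14-d(p,\cdot)$. It suffices to show that $q\leq Cr/D$. If not, there are an admissible sequence and $\eta_j>0$ with
\[
\sup\ qD/(r+\eta_j)\to\infty .
\]
Choose $y_j$ at which at least half of the supremum is attained, and put $s_j=r(y_j)$. Then $D(y_j)/(s_j+\eta_j)\to\infty$, so $s_j\to0$, and $|\Rm|(y_j)\to\infty$.

Rescale by $s_j^{-1}$ as before, and divide the curvature tensor by its norm at $y_j$. On each bounded set, the result is eventually at most $3r^{\alpha-2}\max\{1,r\}$. By \eqref{equ elliptic} it converges smoothly on $M_\beta^\circ$ to a nonzero tensor $R$, which satisfies the Bianchi identities. The Ricci contraction of $R$ vanishes, because $\lambda_j/|\Rm|(y_j)\to0$. This contradicts Proposition \ref{prop curvature Liouville}.
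\end{proof}

\section{Polar coordinates.}\label{sec coord}

In this section we construct the coordinates of Theorem \ref{thm eps}. We decrease $\eps$ and $c$ finitely many times.

\medskip
\emph{Step 1: the radial function.} Mollify $r$, using a partition of unity subordinate to balls of radius a small multiple of $r$. By Lemma \ref{lem scales} we obtain a smooth function $\rho_0=O(r)$ which, at every scale, is as close as we wish in $C^1$ to the function $r$ of the model. By Lemma \ref{lem transform}, the map $(\rho_0,u-u(p))$ is a proper submersion from a neighborhood of $p$, with $\Sigma$ removed, onto $(0,c)\times B^k_c$. The fibers with $\rho_0$ near $c$ are single circles. So all fibers are single circles, and after rescaling each of them is close to a circle of the model. We orient them consistently, and let $T$ be their unit tangent field.

Let $P=\ker du$, and let $\pi$ be the orthogonal projection onto $P$. The plane bundle $P$ is oriented, so it is a Hermitian line bundle, with complex structure $J$ and induced connection $\nabla^P$. Let $F$ be its curvature, and regard $\pi$ as a $P$-valued one-form. Propositions \ref{prop Hessian} and \ref{prop curvature} and the Gauss equation give
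\[
\nabla\pi=O(r^{\alpha-1}),\qquad d^P\pi=O(r^{\alpha-1}),\qquad F=O(r^{\alpha-2}).
\]
The holonomy of $P$ along each circle is close to $e^{\pm2\pi i\beta}\neq1$. Hence the equation $\nabla_T^PY=\pi(T)$ has a unique solution along each circle. These solutions form a smooth section $Y=O(r)$ of $P$, which at every scale is close to the field $r\partial_r$ of the model.

Put $\Xi=\nabla^PY-\pi$. Then $\Xi(T)=0$ and $d^P\Xi=FY-d^P\pi=O(r^{\alpha-1})$. Let $V=O(1)$ be a lift of a coordinate field of the base. Then $[T,V]$ is parallel to $T$, so
\[
\nabla_T^P\big(\Xi(V)\big)=d^P\Xi(T,V).
\]
Solving this equation along the circles, again by means of the nontrivial holonomy, we get $\Xi=O(r^\alpha)$.

Define $\rho=|Y|$, $N=Y/\rho$ and $\sigma=\langle\nabla^PN,JN\rangle$. Then $d\rho=N^\flat+O(r^\alpha)$ and $\rho\sigma=(JN)^\flat+O(r^\alpha)$. With $w=u-u(p)$ this gives
\begin{equation}\label{equ frame}
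g=d\rho^2+\rho^2\sigma^2+h_{ab}\,dw^adw^b+O(r^\alpha),\qquad d\sigma=O(r^{\alpha-2}).
\end{equation}
The map $(\rho,w)$ is again a circle fibration, over $(0,c]\times B^k_c$ for a smaller $c$. From now on ``circle'' refers to its fibers.

\medskip
\emph{Step 2: the angle is constant.} Let $\ell(\rho,w)$ be the integral of $\sigma$ over the circle. It is close to $2\pi\beta$. By Stokes' theorem $d\ell=O(r^{\alpha-1})$. So there is a continuous function $\beta_0(w)$ with $|\ell-2\pi\beta_0(w)|\leq C\rho^\alpha$.

The holonomy of $P$ along the circle is a rotation through $\pm\ell$. Since $\nabla^2u=O(r^{\alpha-1})$, the Levi-Civita holonomy along the circle differs by at most $C\rho^\alpha$ from the sum of this rotation and the identity of $P^\perp$. Its trace therefore tends to $k+2\cos2\pi\beta_0(w)$ as $\rho\to0$. The circles over $(\rho,w)$ and $(\rho,w')$ bound a cylinder of area at most $C\rho$. By Proposition \ref{prop curvature}, the traces of their holonomies differ by at most $C\rho\cdot\rho^{\alpha-1}$. Hence $\cos2\pi\beta_0(w)$ is constant. By continuity $\beta_0$ is constant, and $\ell-2\pi\beta_0=O(r^\alpha)$.

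\medskip
\emph{Step 3: the angular function.} The form $\hat\sigma=2\pi\sigma/\ell$ has integral $2\pi$ over each circle, and $d\hat\sigma=O(r^{\alpha-2})$. Let $V_\rho,V_a$ be the lifts of $\partial_\rho,\partial_{w^a}$ to $\ker\hat\sigma$. They have bounded length. Choose a section of the fibration over $\{\rho=c\}$, with uniformly bounded derivatives, and extend it inwards along $V_\rho$. Define $\theta\in\R/2\pi\Z$ by integrating $\hat\sigma$ along each circle from this section.

The form $\tau=\hat\sigma-d\theta$ vanishes on the circles, and $d\tau=d\hat\sigma$. As in Step 1, the oscillation of $\tau(V_\rho)$ and of $\tau_a=\tau(V_a)$ on each circle is at most $C\rho^{\alpha-1}$. On the section $\tau(V_\rho)=0$. The tangent vector of the section in the direction $w^a$ is $V_a+\tau_a\partial_\theta$, where $\partial_\theta$ is tangent to the circles, $\hat\sigma(\partial_\theta)=1$, and $|\partial_\theta|\leq C\rho$. So along the section
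\[
|\partial_\rho\tau_a|=|d\hat\sigma(V_\rho,V_a+\tau_a\partial_\theta)|\leq C\rho^{\alpha-2}+C\rho^{\alpha-1}|\tau_a| .
\]
Gronwall's inequality, starting from $\rho=c$, gives $|\tau|\leq C\rho^{\alpha-1}$ everywhere.

To obtain bounds for the derivatives of $\tau$ we regularize $\theta$. Cover the base, with bounded overlap, by balls $A$ whose radii are a small multiple of $\rho$. Over $A$, repeat the construction with the section obtained by lifting the radii of $A$ to $\ker\hat\sigma$. This gives $\theta_A$ with $d\theta_A-\hat\sigma=O(r^{\alpha-1})$, including all derivatives. After adding a constant, $\theta_A-\theta$ is a real function bounded by $C\rho^\alpha$. Hence $\theta_A-\theta_{A'}=O(r^\alpha)$ on overlaps. Replace $\theta$ by $\theta+\sum\chi_A(\theta_A-\theta)$, for a subordinate partition of unity with $\chi_A=O(1)$. Then $\rho\sigma=\beta_0\rho\,d\theta+O(r^\alpha)$, and \eqref{equ frame} becomes \eqref{equ edge} with angle $2\pi\beta_0$. For small $c$, the map $(\rho,\theta,w)$ is a diffeomorphism onto its image in $M_{\beta_0}^\circ$.

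\section{Proof of the main theorems.}\label{sec proofs}

\begin{proof}[Proof of Theorem \ref{thm eps}]
The curvature estimate is Proposition \ref{prop curvature}, and the coordinates were constructed off $\Sigma$ in Section \ref{sec coord}. By Lemma \ref{lem scales} and the escape curves, two points of $X\setminus\Sigma$ near $p$ at distance $d$ are joined in $X\setminus\Sigma$ by a curve of length at most $Cd$. So the length distance of $X\setminus\Sigma$ from a fixed point is Lipschitz with respect to $d$, and has gradient at most one almost everywhere. By the Sobolev-to-Lipschitz property of $\RCD$ spaces, the length distance equals $d$ near $p$. Hence the coordinates extend to a bi-Lipschitz homeomorphism of the completions, which takes $\Sigma$ to the axis.

Let $x\in\Sigma\cap B(p,c)$. After a linear change of $w$, \eqref{equ edge} shows that on $B(x,s)$ the metric agrees with $g_{\beta_0}$ up to a factor $1\pm Cs^\alpha$. This gives \eqref{equ volume}, and in particular $\Theta(x)=\beta_0$.
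\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We have $\Theta(p)=\beta$. Rescale along a sequence which produces the tangent cone $M_\beta$. Since $\Theta|_\Sigma$ is continuous at $p$, the hypotheses of Theorem \ref{thm eps} eventually hold, and then $\beta_0=\Theta(p)=\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor generic}]
The set of edge points is open in $\Sigma$. Let $U$ be an open set which meets $\Sigma$, and put $\beta=\sup_{U\cap\Sigma}\Theta$. In the first case $\beta\leq1-\delta$. Since $\Theta$ is lower semicontinuous and $\Sigma_2$ is dense, $\beta$ is also the supremum of $\Theta$ over $U\cap\Sigma_2$. Fix $\alpha<\alpha_\beta$, and choose $p\in U\cap\Sigma_2$ with $\Theta(p)$ so close to $\beta$ that the balls of radius $2$ in $M_{\Theta(p)}$ and $M_\beta$ are $\eps/2$-close. After rescaling, Theorem \ref{thm eps} applies at $p$. So $U$ contains an edge point.

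In the second case $\Theta=\beta$ on $\Sigma_2$, and so $\Theta\leq\beta$ on $\Sigma$. Theorem \ref{thm eps} applies at each point of $\Sigma_2$. At the other points of $\Sigma$ no tangent cone splits off $\R^{m-2}$, so these points form a set of dimension at most $m-3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor Liouville}]
Fix $p\in\Sigma$ and $\alpha=\alpha_\beta/2$. Theorem \ref{thm eps} applies at a sequence of scales $L_j\to\infty$. By \eqref{equ volume}, $|\vartheta(p,s)-\Theta(p)|\leq C(s/L_j)^\alpha$ for each $s$ and all large $j$. So $\vartheta(p,\cdot)$ is constant and $X$ is a cone. It is then isometric to its tangent cone at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm compact}]
Fix $\alpha<\alpha_\beta$ and a small $\eps_1>0$. In an Einstein edge space of angle $2\pi\beta$, call $B(x,t)$ \emph{good} if it is $\eps_1t$-close to a ball of radius $t$ in $M_\beta$, with an arbitrary center. Let $s(x)$ be the supremum of the numbers $s\leq1$ such that $B(x,t)$ is good for all $t\leq s$. This function is locally bounded below by a positive constant.

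If $\eps_1$ is small, then Theorem \ref{thm eps} applies to small good balls centered on $\Sigma$. By Lemma \ref{lem axis}, small good balls which avoid $\Sigma$ have uniform curvature bounds near their centers. Hence, on a region where $s$ is bounded below uniformly in $j$, the metrics and the coordinates \eqref{equ edge} converge. The limit is there a smooth Einstein manifold away from edge points of angle $2\pi\beta$.

It is therefore enough to find $\eps_2>0$, independent of $j$, such that
\begin{equation}\label{equ energy}
t\leq\eps_2,\quad\int_{B(x,t)}|\Rm|^{m/2}\leq\eps_2\quad\Longrightarrow\quad s(x)\geq\eps_2t .
\end{equation}
Indeed, $S$ can then be taken to be the finite set of atoms of mass at least $\eps_2$ of a weak limit of the measures $|\Rm|^{m/2}\,d\Ha^m$.

Suppose that \eqref{equ energy} fails. The usual point selection gives points $y_j$, with $s_j=s(y_j)\to0$, and numbers $L_j\to\infty$, such that $s\geq s_j/2$ on $B(y_j,L_js_j)$ and the integral of $|\Rm|^{m/2}$ over this ball tends to zero. Rescale by $s_j^{-1}$. The limit $X_\infty$ is a complete Einstein edge space of angle $2\pi\beta$, with uniform estimates. It is flat off its singular set, and it has Euclidean volume growth.

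Near a singular point of $X_\infty$ the holonomy around the circles does not depend on the circle. By Step 2 of Section \ref{sec coord}, it is a rotation of a plane through $2\pi\beta$. Its fixed vectors give $k$ parallel one-forms, whose periods vanish because the circles can be made arbitrarily short. So we may replace $u$ by a map with $\nabla^2u=0$. With this map, $\Xi=0$ and $d\sigma=0$ in Section \ref{sec coord}, and we can take $d\theta=\hat\sigma$. Thus every ball of a definite radius in $X_\infty$ is isometric to a ball in $M_\beta$.

By Lemma \ref{lem flat} below, $X_\infty$ is $\R^m$ or $M_\beta$. Lemmas \ref{lem axis} and \ref{lem scales}, together with smooth convergence near regular points, then show that for large $j$ all balls about $y_j$ of radius at most $2s_j$ are good. This contradicts $s(y_j)=s_j$.
\end{proof}

\section{Appendix: flat spaces with cone angle at most $\pi$.}

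The following lemma is close in spirit to the classification of three-dimensional Euclidean cone manifolds by Boileau--Leeb--Porti \cite{BLP}.

\begin{lem}\label{lem flat}
Let $\beta\leq\frac12$, and let $X$ be a complete length space in which every ball of some fixed radius is isometric to a ball in $M_\beta$. If $X$ has Euclidean volume growth, then $X$ is isometric to $\R^m$ or to $M_\beta$.
\end{lem}

\begin{proof}
The space $X$ has non-negative curvature in the sense of Alexandrov \cite{BGP}. If its singular set $\Sigma$ is empty, it is a flat manifold of Euclidean volume growth, hence $\R^m$. Otherwise $\Sigma$ is a complete flat manifold, with a flat normal cone bundle. Let $\iota>0$ be the supremum of the radii on which the normal exponential map is defined and injective. If $\iota=\infty$, then $X$ is the normal cone bundle. The volume growth forces $\Sigma=\R^k$, and so $X=M_\beta$.

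Suppose that $\iota<\infty$. Then there are pairs of distinct normal segments with a common endpoint and with lengths tending to $\iota$. In a Euclidean ball of definite radius about that endpoint, they determine two disjoint pieces of the open tube of radius $\iota$. Each piece is part of a round cylinder, and its distance to the endpoint tends to zero. So the angle between the two segments tends to $\pi$. We obtain curves $\gamma_j$ from $x_j\in\Sigma$ to $x_j'\in\Sigma$, orthogonal to $\Sigma$ at both ends, which are geodesics except for one corner whose turning angle tends to zero.

Since $\beta\leq\frac12$, every direction at an endpoint makes an angle at most $\pi/2$ with $\gamma_j$. Let $\nu$ be a ray from $x_j$, making an angle $\phi$ with $\gamma_j$, and let
\[
b=\lim_{t\to\infty}\big(d(\cdot,\nu(t))-t\big).
\]
This function is concave and $1$-Lipschitz. By the first variation formula, the initial derivative of $b\circ\gamma_j$ is at most $-\cos\phi$. The same formula, applied to an asymptotic ray from $x_j'$, shows that its final derivative is non-negative. By concavity the derivative does not increase along $\gamma_j$, except by $o(1)$ at the corner. Hence $0\leq\cos\phi\leq o(1)$.

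So the measure of the set of directions of rays from $x_j$ tends to zero. But in polar coordinates about $x_j$, Euclidean volume growth bounds this measure below by a positive constant independent of $j$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Al} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{AH} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem{An1} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).

\bibitem{An2} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{AL} M. Atiyah, C. LeBrun, \emph{Curvature, cones and characteristic numbers}, Math. Proc. Cambridge Philos. Soc. 155 (2013).

\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

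\bibitem{BKMR} J. Bertrand, C. Ketterer, I. Mondello, T. Richard, \emph{Stratified spaces and synthetic Ricci curvature bounds}, Ann. Inst. Fourier 71 (2021).

\bibitem{BLP} M. Boileau, B. Leeb, J. Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).

\bibitem{dBS} M. de Borbon, C. Spotti, \emph{SNC K\"ahler--Einstein metrics and RCD spaces}, arXiv:2601.18741.

\bibitem{BGP} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).

\bibitem{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).

\bibitem{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

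\bibitem{CDS} X. Chen, S. Donaldson, S. Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds. II}, J. Amer. Math. Soc. 28 (2015).

\bibitem{CW} X. Chen, Y. Wang, \emph{On the regularity problem of complex Monge--Amp\`ere equations with conical singularities}, arXiv:1405.1021.

\bibitem{DG1} G. De Philippis, N. Gigli, \emph{From volume cone to metric cone in the nonsmooth setting}, Geom. Funct. Anal. 26 (2016).

\bibitem{DG2} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{Di} Y. Ding, \emph{An existence theorem of harmonic functions with polynomial growth}, Proc. Amer. Math. Soc. 132 (2004).

\bibitem{Don} S. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, in Essays in Mathematics and its Applications, Springer, 2012.

\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

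\bibitem{GP} H. Guenancia, M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).

\bibitem{HK} C. Hodgson, S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).

\bibitem{JMR} T. Jeffres, R. Mazzeo, Y. Rubinstein, \emph{K\"ahler--Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).

\bibitem{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem{Kl} J. J. Klemmensen, \emph{A Liouville theorem and $C^\alpha$-estimate for Calabi--Yau cones}, arXiv:2502.02361.

\bibitem{LN} N. Li, A. Naber, \emph{Quantitative estimates on the singular sets of Alexandrov spaces}, Peking Math. J. 3 (2020).

\bibitem{MM} R. Mazzeo, G. Montcouquiol, \emph{Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra}, J. Differential Geom. 87 (2011).

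\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem{Ti} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).

\end{thebibliography}

\end{document}
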